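# Self-similar singularities of the harmonic map heat flow into the two-sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study backward self-similar solutions of the heat flow for harmonic maps from $\mathbb R^d$ into $\mathbb S^2$, the purely dissipative case of the Landau–Lifshitz–Gilbert equation. For every $d\ge4$ we construct infinitely many smooth non-constant profiles whose gradient is $O(1/|x|)$. Hence $\mathbb S^2$ carries quasi-harmonic spheres, and the flow has isolated singularities of type I. The same construction gives infinitely many smooth non-constant harmonic maps from the round sphere $\mathbb S^n$ into $\mathbb S^2$, for every $n\ge5$. Each solution is a thin, rapidly twisting wall whose position is a closed orbit of a second order ODE. The cases $d=3$ and $n=4$ are not settled.

## 1. Introduction and statement of results

This paper is concerned with the heat flow for harmonic maps
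$$\partial_tm=\Delta m+|\nabla m|^2m,\qquad x\in\mathbb R^d,\tag{HF}$$
where $m$ takes values in the unit sphere $\mathbb S^2\subset\mathbb R^3$. It is the Landau–Lifshitz–Gilbert (LLG) equation of ferromagnetism with the precession term removed.

The simplest way for a singularity to form is through a solution
$$m(x,t)=u\big(x/\sqrt{-t}\big),\qquad t<0.\tag{1.1}$$
The profile then satisfies
$$\Delta u-\tfrac12x\cdot\nabla u+|\nabla u|^2u=0,\tag{1.2}$$
the Euler–Lagrange equation of $E(u)=\int|\nabla u|^2e^{-|x|^2/4}dx$. A smooth non-constant solution with $E(u)<\infty$ is called a *shrinker*, or a *quasi-harmonic sphere*.

By Struwe's monotonicity formula [20], shrinkers model the singularities of type I, those with $|\nabla m|\le C|t|^{-1/2}$. In the theory of Lin and Wang [14, 15], shrinkers and harmonic maps from round spheres are the two obstructions to the regularity of the flow. Their existence is therefore a basic question about any target.

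For larger spheres much is known. Fan [7] found corotational shrinkers $\mathbb R^d\to\mathbb S^d$ for $3\le d\le6$, and Gastel [8] found further equivariant ones. Stability is studied in [2], and there are no corotational shrinkers for $d\ge7$ [3]. Harmonic maps between spheres are given by the join and Hopf constructions [19, 6]. The general existence theorem of Karpukhin and Stern [11] requires a target without stable minimal two-spheres, which excludes $\mathbb S^2$.

For the target $\mathbb S^2$, the singularities whose structure is understood come from the concentration of harmonic two-spheres at a faster rate [4, 5] (see [21] for LLG). When $d=1$, Gutiérrez and de Laire described the forward and the backward self-similar solutions of LLG [9, 10]. The backward profiles for (HF) satisfy $|u'|=ce^{x^2/4}$, so their energy is infinite. The Hopf fibration is a harmonic map $\mathbb S^3\to\mathbb S^2$, but for $n\ge4$ all polynomial maps $\mathbb S^n\to\mathbb S^2$ are constant [22]. To the best of our knowledge, no example was known for either of the following questions.

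- **Q1.** Is there a shrinker with values in $\mathbb S^2$, in any dimension?
- **Q2.** Is there a smooth non-constant harmonic map from the round $\mathbb S^n$ into $\mathbb S^2$, for any $n>3$?

Our first result answers Q1.

**Theorem 1.1.** *Let $d\ge4$. There is a sequence of smooth non-constant solutions $u_j:\mathbb R^d\to\mathbb S^2$ of (1.2) such that:*

*(i) $|\nabla u_j(x)|\le C_j(1+|x|)^{-1}$, and $E(u_j)\to\infty$.*

*(ii) The solution $m_j$ of (HF) given by (1.1) extends smoothly to $(\mathbb R^d\times(-\infty,0])\setminus\{(0,0)\}$, and $\|\nabla m_j(\cdot,t)\|_{L^\infty}=c_j|t|^{-1/2}$ with $c_j>0$.*

The second answers Q2. On $\mathbb S^n$, $E$ denotes the Dirichlet energy.

**Theorem 1.2.** *Let $n\ge5$. There is a sequence of smooth harmonic maps $u_j:\mathbb S^n\to\mathbb S^2$ with $E(u_j)\to\infty$.*

Both follow from a more precise statement.

**Theorem 1.3.** *Let $M=\mathbb R^d$ with $d\ge4$, or $M=\mathbb S^n$ with $n\ge5$. There is $\mu_0>\sqrt2$ such that every rational $\mu\in(\sqrt2,\mu_0)$ determines a compact embedded hypersurface $\Sigma\subset M$ with the following property. For all large integers $k$ with $\mu k\in\mathbb N$, there is a smooth map $u_k:M\to\mathbb S^2$, solving (1.2) or the harmonic map equation respectively, such that:*

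*(i) Rotating the first two coordinates by an angle $\phi$ rotates $u_k$ about $e_3$ by the angle $\mu k\phi$.*

*(ii) As $k\to\infty$, $u_k\to e_3$ locally uniformly on one side of $\Sigma$, and $u_k\to-e_3$ on the other.*

*(iii) $E(u_k)/k$ has a finite positive limit.*

*(iv) If $M=\mathbb R^d$, then $|\nabla u_k(x)|\le C_k(1+|x|)^{-1}$.*

We add three remarks.

(a) Composing with a totally geodesic embedding gives isolated type I singularities for maps $\mathbb R^d\to\mathbb S^N$, for all $d\ge4$ and $N\ge2$.

(b) For $n\ge5$, the maps $u_j(x/|x|)$ are homogeneous harmonic maps $\mathbb R^{n+1}\to\mathbb S^2$ with an isolated singularity.

(c) The proof rests on the equality of two frequencies of an ODE. For $\mathbb R^3$ and $\mathbb S^4$ these frequencies have ratio $\sqrt2$, and we prove nothing in those two cases.

Our approach has a formal resemblance to the scheme of [9]. There a sphere-valued profile is written in a stereographic coordinate and reduced to a second order ODE for a complex function $f$. That ODE is then analysed through the quadratic quantities $|f|^2$, $\operatorname{Re}(\bar ff')$ and $\operatorname{Im}(\bar ff')$.

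We use the logarithm of the stereographic coordinate as the *independent* variable. Our ODE then describes a plane curve $f$, the cross-section of $\Sigma$. In quadratic variables, the search for its small closed orbits reduces to completing squares. We find one with $\operatorname{Im}(\bar ff')\ne0$, and this is what makes $\Sigma$ embedded.

Unlike in [9], the reduction is only asymptotic in $k$, so a singular perturbation argument is needed as well. It follows the pattern of the Allen–Cahn constructions [18], with approximate solutions of high order as in [16]. The limiting functional is found as in membrane theory [13], and the treatment of resonant periodic orbits is classical [17]. Twisted toroidal walls appear in the physics literature [12]. The link between maps into surfaces and minimal fibres goes back to [1].

Section 2 reduces both problems to two dimensions. Section 3 derives the ODE, finds the closed orbit, builds an approximate solution and studies its linearization. Section 4 contains the proofs of the theorems. One explicit computation is left to the Appendix.

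## 2. Equivariant self-similar solutions

We treat two settings at once.

- **(G)** $M=\mathbb R^d=\mathbb R^2\times\mathbb R^{b+1}$, with $b=d-3\ge1$. Here $dV=e^{-|x|^2/4}dx$ and $\Delta_*=\Delta-\frac12x\cdot\nabla$.
- **(S)** $M=\mathbb S^n\subset\mathbb R^2\times\mathbb R^{a+1}\times\mathbb R^{b+1}$, with $a+b=n-3$, $b\ge1$ and $a\in\{b,b+1\}$. Here $dV$ is the volume measure and $\Delta_*$ is the Laplace–Beltrami operator.

Let $D=\dim M$, and let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(dV)$. The equation to be solved is
$$\tau(u):=\Delta_*u+|\nabla u|^2u=0.$$
The first variation of $E(u)=\|\nabla u\|^2$ along a tangent field $v$ is $-2\langle\tau(u),v\rangle$.

Let $(r,\varphi)$ be polar coordinates in $\mathbb R^2$, and let $r_1,r_2$ be the radii in $\mathbb R^{a+1},\mathbb R^{b+1}$. The points with positive radii project onto an open quadrant $\Omega$ in case (G), and onto an open spherical octant $\Omega$ in case (S). Let $g$ be $r^{-2}$ times the standard metric of $\Omega$. Set, respectively,
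$$w=r\,r_2^{\,b}\,e^{-(r^2+r_2^2)/4},\qquad w=r\,r_1^{\,a}\,r_2^{\,b}.$$
The measure $dV$ projects to $c_0wr^2dA_g$, for a constant $c_0>0$.

Let $R(\phi)$ be the rotation by $\phi$ about $e_3$, and let $\ell\in\mathbb N$. A map or vector field is *$\ell$-equivariant* if it has the form $u=R(\ell\varphi)U$ with $U$ defined on $\Omega$. For such a map,
$$E(u)=c_0\int_\Omega\big(|\nabla U|_g^2+\ell^2(1-U_3^2)\big)\,w\,dA_g.\tag{2.1}$$
If $U$ is smooth and equals $e_3$ or $-e_3$ outside a compact subset of $\Omega$, then $u$ is smooth on $M$.

We use global coordinates $(s,\eta)$ on $\Omega$, centred at the maximum of $w$. In case (G), set
$$r=\sqrt2\,e^s,\qquad r_2=\sqrt2(\sqrt b+\eta),\qquad \kappa=1,\qquad\nu=b^{-1/2}.$$
In case (S), write $r=\operatorname{sech}\varrho$ and $(r_1,r_2)=\tanh\varrho\,(\cos\omega,\sin\omega)$. Define $\varrho_0,\omega_0$ by $\sinh^2\varrho_0=a+b$ and $\tan^2\omega_0=b/a$, and set
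$$s=\varrho_0-\varrho,\qquad\eta=\sqrt{a+b}\,(\omega-\omega_0),\qquad\kappa=1+\frac1{a+b},\qquad\nu=\frac{a-b}{\sqrt{ab(a+b)}}.$$
In both cases $\Omega$ becomes a product of intervals, and
$$g=ds^2+(\cosh s-\sqrt\kappa\sinh s)^2d\eta^2.\tag{2.2}$$
With $w_0=w(0,0)$, and up to terms of order five (see the Appendix),
$$\log\frac w{w_0}=-s^2-\eta^2-\frac{1+\kappa}{3\sqrt\kappa}s^3+\frac\nu3\eta^3+\Big(\frac16-\frac{\kappa+\kappa^{-1}}4\Big)s^4-\Big(\frac{\nu^2}4+\frac{2(\kappa-1)}3\Big)\eta^4.\tag{2.3}$$
The parameters satisfy
$$\kappa=1,\ \nu^2\le1\ \text{ in (G)};\qquad\kappa=\tfrac32,\ \nu=0\ \text{ if }n=5;\qquad1<\kappa\le\tfrac43,\ \nu^2\le\tfrac16\ \text{ if }n\ge6.\tag{2.4}$$

## 3. Integration of the reduced system

### 3.1. Reduction to a second order ODE

The point of $\mathbb S^2$ with stereographic coordinate $e^{\sigma+i\vartheta}$ is
$$W(\sigma,\vartheta)=(\operatorname{sech}\sigma\cos\vartheta,\ \operatorname{sech}\sigma\sin\vartheta,\ \tanh\sigma).$$
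The map $W$ is conformal with factor $\operatorname{sech}\sigma$. We write $\rho(\sigma)=\operatorname{sech}^2\sigma$.

Let $\ell=\mu k$. Let $X(\xi,\theta)$ be an orientation-preserving embedding of a strip in $\mathbb R\times\mathbb S^1$ into $\Omega$. Define $U$ on its image by
$$U(X(\xi,\theta))=W(\sigma,k\theta),\qquad\sigma=k\xi.\tag{3.1}$$
After a change of variables, the contribution of this image to (2.1) is
$$c_0k^2\iint\rho(k\xi)\,F(X,X_\xi,X_\theta)\,d\xi\,d\theta,\qquad F(X,p,q)=w(X)\Big(\frac{|p|_g^2+|q|_g^2}J+\mu^2J\Big),\tag{3.2}$$
where $J=dA_g(p,q)>0$. The function $F$ does not depend on $k$.

Derivatives and dot products in $\Omega$ are taken in the coordinates $(s,\eta)$. We write $F''$ for the Hessian of $F$ in all three arguments.

**Lemma 3.1.** *For $q\ne0$, the function $p\mapsto F(X,p,q)$ has a unique minimum point $p_*(X,q)$ in $\{J>0\}$. This point is smooth in $(X,q)$, and the minimum value is*
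$$F_0(X,q)=2w(X)\sqrt{1+\mu^2|q|_g^2}.$$
*At $(X,p_*,q)$, the Hessian of $F$ in $(p,q)$ is positive definite. Given vectors $Y,Z$, there is a unique $P$ with $F''[(Y,P,Z),(0,\cdot,0)]=0$, and for this $P$*
$$F''[(Y,P,Z),(\tilde Y,0,\tilde Z)]=F_0''[(Y,Z),(\tilde Y,\tilde Z)].\tag{3.3}$$

*Proof.* Let $p_1>0$ and $p_2$ be the components of $p$ normal and tangent to $q$. Then
$$\frac Fw=\frac{p_1^2+p_2^2+|q|_g^2}{p_1|q|_g}+\mu^2p_1|q|_g.$$
The minimum is attained only at $p_2=0$, $p_1=|q|_g(1+\mu^2|q|_g^2)^{-1/2}$. It has the stated value, and $F_{pp}>0$ there.

Differentiating $F_p(X,p_*,q)=0$ shows that $P$ is the derivative of $p_*$ in the direction $(Y,Z)$. Differentiating $F_0=F(X,p_*,q)$ twice then gives (3.3). Thus the Schur complement of $F_{pp}$ in the $(p,q)$-Hessian is $(F_0)_{qq}$, which is positive definite. ∎

As $k\to\infty$, the weight in (3.2) concentrates at $\xi=0$. This leads to the functional
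$$\mathcal L(\gamma)=\int_0^{2\pi}F_0(\gamma,\gamma')\,d\theta$$
on closed curves in $\Omega$, and to its Euler–Lagrange equation
$$(F_0)_X(\gamma,\gamma')-\frac d{d\theta}(F_0)_q(\gamma,\gamma')=0.\tag{3.4}$$
Let $\mathcal J$ be the linearization of (3.4) at a solution $\gamma$. It is a self-adjoint elliptic operator on $\mathbb S^1$, and $\mathcal J\gamma'=0$.

### 3.2. The second order equation. Closed orbits

**Proposition 3.2.** *There is $\mu_0>\sqrt2$ such that, for $\mu\in(\sqrt2,\mu_0)$, equation (3.4) has a smooth $2\pi$-periodic solution $\gamma$ which is an embedding of $\mathbb S^1$ and satisfies $\ker\mathcal J=\mathbb R\gamma'$.*

*Proof.* The function $F_0$ is smooth also at $q=0$, and $\gamma=0$ solves (3.4). By (2.2) and (2.3), the quadratic part of $F_0/(2w_0)$ at this solution is
$$\tfrac12\mu^2(s'^2+\eta'^2)-s^2-\eta^2.$$
For $\mu^2=2$, the kernel of the linearized equation consists of the curves
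$$\gamma_{A,B}=(Ae^{i\theta}+\bar Ae^{-i\theta},\ Be^{i\theta}+\bar Be^{-i\theta}),\qquad(A,B)\in\mathbb C^2.$$

We apply the Lyapunov–Schmidt reduction in $C^2(\mathbb S^1)$. For $(A,B,\mu)$ near $(0,0,\sqrt2)$ there is a unique small $\psi$, orthogonal to this kernel, for which $\gamma_{A,B}+\psi$ solves (3.4) modulo the kernel. It depends smoothly on $(A,B,\mu)$. Moreover $\psi=O(|A|^2+|B|^2)$, because the linearized equation preserves Fourier modes for every $\mu$.

Critical points of the reduced function
$$\Phi(A,B,\mu)=\frac{\mathcal L(\gamma_{A,B}+\psi)}{4\pi w_0}$$
give solutions of (3.4). At such a point, $\ker\mathcal J$ is isomorphic to the kernel of the Hessian of $\Phi$.

Shifting $\theta$ multiplies $(A,B)$ by a unit complex number and preserves $\Phi$. We therefore introduce the quadratic variables
$$z_1=|A|^2,\qquad z_2=|B|^2,\qquad y+ih=A\bar B,\qquad I=z_1+z_2.$$
They satisfy $y^2+h^2=z_1z_2$. Where $h>0$, the triple $(z_1,z_2,y)$ is a coordinate system on $\mathbb C^2/\mathbb S^1$. Writing $\gamma_{A,B}$ as $f=s+i\eta$, we have $\operatorname{Im}(\bar ff')=4h$. Hence $\gamma_{A,B}$ is a non-degenerate ellipse exactly when $h\ne0$.

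The function $\Phi$ is even in $(A,B)$, and its quadratic part is $(\mu^2-2)I$. We show in the Appendix that its quartic part at $\mu^2=2$ is
$$\Lambda=\tfrac23\Big(-(2+\kappa)I^2+(3-\kappa^{-1})z_1^2+(5-\nu^2)z_2^2+4(2-\kappa)y^2+4\nu\sqrt\kappa\,z_2y\Big).\tag{3.5}$$
Consequently, with $\mu^2=2+\delta^2$,
$$\delta^{-4}\big(\Phi(\delta A,\delta B,\mu)-1\big)\to I+\Lambda\quad\text{in }C^2_{\rm loc}\text{ as }\delta\to0.\tag{3.6}$$

Define
$$\alpha_1=3-\frac1\kappa,\qquad\alpha_2=5-\frac{2\nu^2}{2-\kappa},\qquad\alpha_3=\frac{\nu\sqrt\kappa}{2(2-\kappa)},\qquad\alpha_0=2+\kappa-\frac{\alpha_1\alpha_2}{\alpha_1+\alpha_2}.$$
By (2.4) we have $2\le\alpha_1\le\frac73$, $\alpha_2\ge3$, $\alpha_3^2\le\frac14$ and $\alpha_0>3-\alpha_1>0$. Completing squares gives
$$I+\Lambda=I-\frac23\alpha_0I^2+\frac23\,\frac{(\alpha_1z_1-\alpha_2z_2)^2}{\alpha_1+\alpha_2}+\frac83(2-\kappa)(y+\alpha_3z_2)^2.$$
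This function of $(z_1,z_2,y)$ has a non-degenerate critical point at
$$I=\frac3{4\alpha_0},\qquad\alpha_1z_1=\alpha_2z_2,\qquad y=-\alpha_3z_2.$$
There $z_1,z_2>0$ and $z_1z_2-y^2=(\alpha_2/\alpha_1-\alpha_3^2)z_2^2>0$, so the point lies in the chart $h>0$.

By (3.6) and the implicit function theorem, it persists as a non-degenerate critical point on $\mathbb C^2/\mathbb S^1$ for small $\delta>0$. The resulting solution $\gamma$ is smooth and has $\dim\ker\mathcal J=1$. Finally, $\gamma/\delta$ converges in $C^2$ to a non-degenerate ellipse, so $\gamma$ is an embedding for small $\delta$. ∎

From now on we fix a rational $\mu\in(\sqrt2,\mu_0)$ and this curve $\gamma$, and put $p_0=p_*(\gamma,\gamma')$. The integer $k$ is large, with $\ell=\mu k\in\mathbb N$. Constants $c,C>0$ do not depend on $k$.

### 3.3. The wall. Asymptotics

Set $T=(\log k)^2$, so that $e^{-cT}$ decays faster than any power of $k$. Set also $N=2D+3$.

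**Proposition 3.3.** *For large $k$ there are an embedding $X$ of the strip $\{|\sigma|\le4T\}$ into $\Omega$ and a smooth $\ell$-equivariant map $\bar u=R(\ell\varphi)U$ with the following properties. We call the part of $M$ lying over the image of $X$ the* wall.

*(i) $(X,X_\xi,X_\theta)\to(\gamma,p_0,\gamma')$ uniformly as $k\to\infty$, and the second derivatives of $X$ in $(\xi,\theta)$ are $O(k)$.*

*(ii) $U$ is given by (3.1) for $|\sigma|\le2T$. On the wall, $|\nabla\bar u|\le Ck\operatorname{sech}\sigma$ and $|\bar u_3|\ge|\tanh\sigma|$. On its two sides, $\bar u=e_3$ and $\bar u=-e_3$.*

*(iii) $|\tau(\bar u)|\le k^{-N}$ on $M$, and $|\tau(\bar u)|\le k^{-N}\operatorname{sech}\sigma$ for $|\sigma|\le2T$.*

*Proof.* Let $\varepsilon=1/k$. The first variation of (3.2) in the direction $Y$ is $c_0k^2\iint\rho\,\mathcal R\cdot Y\,d\xi\,d\theta$, where
$$\mathcal R=G-\varepsilon^{-1}\rho^{-1}\partial_\sigma(\rho F_p),\qquad G=F_X-\partial_\theta F_q.$$
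We first solve $\mathcal R=0$ in formal power series.

Let $\mathcal P$ be the algebra of smooth functions of $(\sigma,\theta)$ whose derivatives of every order, including order zero, grow at most polynomially in $\sigma$. For $f\in\mathcal P$ put
$$[f]=\frac12\int_{\mathbb R}\rho f\,d\sigma,\qquad\mathcal Kf=\frac1\rho\int_{-\infty}^\sigma\rho\,(f-[f])=-\frac1\rho\int_\sigma^\infty\rho\,(f-[f]).$$
These two expressions and the identity $\partial_\sigma\mathcal Kf=2\tanh\sigma\,\mathcal Kf+f-[f]$ show that $\mathcal K$ preserves $\mathcal P$.

We look for
$$X=\sum_{j\ge0}\varepsilon^j\Big(\Gamma_j(\theta)+\varepsilon\int_0^\sigma P_j\Big),\qquad\text{so that}\qquad X_\xi=\sum_{j\ge0}\varepsilon^jP_j,$$
with $\Gamma_0=\gamma$, $P_0=p_0$ and $P_j\in\mathcal P^2$. We also look for a series $\lambda=\sum_{j\ge1}\varepsilon^j\lambda_j$ with real coefficients. The equations are
$$F_p=\varepsilon\mathcal KG,\qquad[G]=\lambda\gamma'.\tag{3.7}$$
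At order zero they hold by Lemma 3.1 and (3.4).

At order $j\ge1$ the first equation reads
$$F_{pp}P_j+F_{pX}\Gamma_j+F_{pq}\Gamma_j'=f_j,$$
where the coefficients are evaluated at $(\gamma,p_0,\gamma')$ and $f_j\in\mathcal P^2$ is determined by the earlier terms. This gives $P_j$ in terms of $\Gamma_j$. By (3.3), the second equation then becomes
$$\mathcal J\Gamma_j=\lambda_j\gamma'+g_j,$$
with $g_j(\theta)$ smooth and known. Since $\ker\mathcal J=\mathbb R\gamma'$, there is a choice of $\lambda_j$ for which it is solvable.

Equations (3.7) give $\mathcal R=\lambda\gamma'$. On the other hand, integrating by parts term by term,
$$\iint\rho\,\mathcal R\cdot X_\theta\,d\sigma\,d\theta=\iint\rho\,\partial_\theta\big(F(X,X_\xi,X_\theta)\big)\,d\sigma\,d\theta=0.$$
The series $\iint\rho\,\gamma'\cdot X_\theta$ has a non-zero constant term. Hence $\lambda=0$, and $\mathcal R=0$ formally.

Now truncate the series for $X$ at $j=N+2$. For $|\sigma|\le4T$ all coefficients are bounded by powers of $T$. This gives (i), and Taylor's formula gives
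$$|\mathcal R|\le C\varepsilon^{N+2}T^C.\tag{3.8}$$
The map $\gamma(\theta)+\xi p_0(\theta)$ embeds a fixed strip, and $X$ differs from it by $o(1)$ in $C^1$. So $X$ is an embedding for large $k$.

Fix $\chi\in C_c^\infty(-2,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. With $\zeta=\chi(\sigma/2T)\operatorname{sech}\sigma$, define
$$U(X)=\big(\zeta\cos k\theta,\ \zeta\sin k\theta,\ \operatorname{sgn}(\sigma)\sqrt{1-\zeta^2}\big),$$
and extend $U$ by $\pm e_3$ on the two sides. Then (ii) holds.

Where $|\sigma|\le2T$, varying $X$ by $Y$ varies $U$ by $-dU(Y)$. The map $Y\mapsto dU(Y)$ is onto the tangent plane, and $|dU(Y)|$ is comparable to $k\operatorname{sech}\sigma\,|Y|$. Comparing the two formulas for the first variation yields
$$|\tau(\bar u)|\le Ck\operatorname{sech}\sigma\,|\mathcal R|.$$
Where $2T\le|\sigma|\le4T$, we have $|\tau(\bar u)|\le Ck^Ce^{-2T}$. Together with (3.8), these bounds prove (iii). ∎

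### 3.4. The linearized equation. Dependence on $k$

Let $\Pi$ be the orthogonal projection onto $\bar u^\perp$. On $\ell$-equivariant fields $v$ with $v\cdot\bar u=0$, consider the form
$$Q(v,\tilde v)=\int_M\big(\nabla v\cdot\nabla\tilde v-|\nabla\bar u|^2\,v\cdot\tilde v\big)\,dV$$
in $H^1(dV)$. The associated self-adjoint operator is $Lv=-\Pi\Delta_*v-|\nabla\bar u|^2v$.

Rotations about $e_3$ produce the approximate null vector $v_0=e_3\times\bar u$. It is supported in the wall, and
$$Lv_0=-\Pi\big(e_3\times\tau(\bar u)\big),\qquad c/k\le\|v_0\|^2\le C/k.\tag{3.9}$$

**Proposition 3.4.** *For large $k$, every $v$ in the domain of $L$ with $\langle v,v_0\rangle=0$ satisfies $\|v\|\le C\|Lv\|$.*

*Proof.* Otherwise, along a sequence $k\to\infty$, there are fields $v$ with $\|v\|=1$, $\langle v,v_0\rangle=0$ and $\|Lv\|\to0$. We use the identity
$$Q(\beta v,\beta v)=\langle Lv,\beta^2v\rangle+\int|\nabla\beta|^2|v|^2dV,\tag{3.10}$$
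valid for bounded Lipschitz functions $\beta$ on $M$ that depend only on the point of $\Omega$.

*Step 1. The field concentrates on the wall.* Every equivariant tangent field $\tilde v$ satisfies
$$|\nabla\tilde v|^2\ge\ell^2r^{-2}(\tilde v_1^2+\tilde v_2^2)\ge\ell^2r^{-2}\bar u_3^2\,|\tilde v|^2.\tag{3.11}$$
Let $\beta=e^{\delta(|\sigma|-T)}$ where $|\sigma|\le T$, and $\beta=1$ elsewhere. By Proposition 3.3 we can fix $\delta>0$ small and $\sigma_0$ large, independently of $k$, so that
$$|\nabla\bar u|^2+|\nabla\log\beta|^2\le\tfrac12\ell^2r^{-2}\bar u_3^2\quad\text{outside }\{|\sigma|\le\sigma_0\}.$$
Then (3.10) and (3.11) give
$$\tfrac12\|\nabla(\beta v)\|^2\le\|Lv\|+Ck^2e^{-2\delta(T-\sigma_0)}\to0.$$
Using (3.11) once more,
$$\int_{M\setminus\{|\sigma|<T\}}\big(|\nabla v|^2+k^2r^{-2}|v|^2\big)\,dV\to0.\tag{3.12}$$

Put $v^{\rm in}=\chi(\sigma/T)v$ and $v^{\rm out}=v-v^{\rm in}$. By (3.12), $\|\nabla v^{\rm out}\|\to0$ and $\|v^{\rm out}/r\|\to0$. Also $\|rv^{\rm out}\|$ is bounded. This is clear in case (S), and in case (G) it follows from the Gaussian inequality $\||x|f\|\le C(\|f\|+\|\nabla f\|)$. By Cauchy–Schwarz, $\|v^{\rm out}\|\to0$. Hence, by (3.10) and (3.12),
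$$\|v^{\rm in}\|\to1,\qquad Q(v^{\rm in},v^{\rm in})\to0.\tag{3.13}$$

*Step 2. Change of variables.* For an $\mathbb R^2$-valued function $Y$ supported in $\{|\sigma|<2T\}$, set
$$v[Y]=-k^{-1/2}R(\ell\varphi)\,dU(Y),\qquad\mathsf jY=(Y,\ kY_\sigma,\ Y_\theta).$$
Let $\|\cdot\|_\rho$ be the norm of $L^2(\rho\,d\sigma\,d\theta)$, and let $X'$ be the matrix $(X_\xi,X_\theta)$. By (3.1),
$$\langle v[Y],v[\tilde Y]\rangle=c_0\iint\rho\;(X'^{-1}Y)\cdot(X'^{-1}\tilde Y)\;wr^2J\,d\sigma\,d\theta.\tag{3.14}$$
In particular $\|v[Y]\|$ is comparable to $\|Y\|_\rho$.

For smooth $Y$, let $u_t$ be the map obtained by replacing $X$ with $X+tk^{-1/2}Y$. At $t=0$,
$$\frac{d^2}{dt^2}E(u_t)=2Q(v[Y],v[Y])-2\langle\tau(\bar u),\partial_t^2u_t\rangle.$$
Differentiating (3.1) twice gives $|\partial_t^2u_t|\le Ck\operatorname{sech}\sigma\,|\mathsf jY|^2$. We can also compute the left side from (3.2). Using Proposition 3.3(iii) and polarizing, we obtain
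$$Q(v[Y],v[\tilde Y])=\frac{c_0}2\iint\rho\,F''[\mathsf jY,\mathsf j\tilde Y]\,d\sigma\,d\theta+o(1)\,\|\mathsf jY\|_\rho\|\mathsf j\tilde Y\|_\rho.\tag{3.15}$$
By Proposition 3.3(i), we may evaluate $F''$ at $(\gamma,p_0,\gamma')$ in this formula. By density it holds for $Y,\tilde Y\in H^1$.

*Step 3. Passage to the limit.* Write $v^{\rm in}=v[Y]$. Lemma 3.1 gives
$$F''[\mathsf jY,\mathsf jY]\ge c|\mathsf jY|^2-C|Y|^2.$$
So (3.13)–(3.15) show that $\|\mathsf jY\|_\rho$ is bounded.

The weight $\rho$ is comparable to $e^{-2|\sigma|}$ and therefore satisfies a Poincaré inequality. Thus $\|Y-[Y]\|_\rho\le C\|Y_\sigma\|_\rho\le C/k$. Moreover $[Y]$ is bounded in $H^1(\mathbb S^1)$. Along a subsequence, in $L^2(\rho\,d\sigma\,d\theta)$,
$$Y\to Y_\infty(\theta),\qquad Y_\theta\rightharpoonup Y_\infty'(\theta),\qquad kY_\sigma\rightharpoonup P_\infty(\sigma,\theta).$$
By (3.13) and (3.14), $Y_\infty\ne0$.

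Take $Z\in C^\infty(\mathbb S^1;\mathbb R^2)$ and $P\in C_c^\infty(\mathbb R\times\mathbb S^1;\mathbb R^2)$, and let
$$\tilde Y=\chi(\sigma/T)\Big(Z+\frac1k\int_0^\sigma P\Big).$$
Then $\mathsf j\tilde Y\to(Z,P,Z')$ in $L^2(\rho\,d\sigma\,d\theta)$. On the support of $v^{\rm out}$, the field $v[\tilde Y]$ and its gradient are $O(k^Ce^{-T})$. Hence
$$Q(v^{\rm in},v[\tilde Y])=\langle Lv,v[\tilde Y]\rangle-Q(v^{\rm out},v[\tilde Y])\to0.$$
Passing to the limit in (3.15),
$$\iint\rho\,F''[(Y_\infty,P_\infty,Y_\infty'),(Z,P,Z')]\,d\sigma\,d\theta=0.$$
With $Z=0$, this says that $P_\infty$ is the vector associated with $(Y_\infty,Y_\infty')$ in Lemma 3.1. With $P=0$ and (3.3), it then says that $\mathcal JY_\infty=0$. So $Y_\infty=c_*\gamma'$ for some constant $c_*\neq0$.

Finally, $k^{1/2}v_0=k^{-1/2}R(\ell\varphi)\,dU(X_\theta)$ on the support of $v^{\rm in}$. By (3.14), $\langle v^{\rm in},k^{1/2}v_0\rangle$ converges to a non-zero multiple of $c_*$. But this product equals $-\langle v^{\rm out},k^{1/2}v_0\rangle$, which tends to zero by (3.9). This is a contradiction. ∎

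## 4. Proof of the main results

We first convert Proposition 3.4 into a pointwise estimate. On equivariant tangent fields of class $C^1$ and $C^0$ respectively, define
$$\|v\|_*=\sup\big(|v|+(1+|x|)|\nabla v|\big),\qquad\|f\|_{**}=\sup\,(1+|x|)^2|f|.$$
In case (S) we have $|x|=1$, and the weights play no role.

**Lemma 4.1.** *For large $k$ there is a linear map $f\mapsto(v,\lambda)$, defined for $\|f\|_{**}<\infty$, such that $\lambda\in\mathbb R$ and*
$$Lv=f+\lambda v_0,\qquad\|v\|_*\le Ck^D\|f\|_{**}.$$

*Proof.* The compression of $L$ to $v_0^\perp$ is self-adjoint. By (3.9), $\|Lv_0\|/\|v_0\|\to0$, so Proposition 3.4 shows that the compression has a uniformly bounded inverse. This gives $v$ and $\lambda$ with $\|v\|\le C\|f\|$ and $|\lambda|\le Ck^{1/2}\|f\|$.

Since $v\cdot\bar u=0$, the equation can be written as
$$\Delta_*v=-f-\lambda v_0-|\nabla\bar u|^2v-\big(2\nabla\bar u\cdot\nabla v+v\cdot\tau(\bar u)\big)\bar u.$$
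The coefficients of $\nabla v$ and $v$ are $O(k)$ and $O(k^2)$. Interior $W^{2,p}$ estimates on balls of radius $1/k$ show that $v\in C^1$ and that, on any fixed compact set,
$$|v|+|\nabla v|\le Ck^{D/2+1}\|f\|_{**}.\tag{4.1}$$
This settles case (S).

In case (G), fix $r_0\ge2\sqrt d$ such that the wall lies in $\{|x|<r_0\}$. For $|x|\ge r_0$ we have $-\Delta_*v=f$ and
$$\Delta_*|x|^{-2}=|x|^{-2}+(8-2d)|x|^{-4}\ge\tfrac12|x|^{-2}.$$
Therefore
$$\sup_{|x|=r_0}|v|+2\|f\|_{**}\big(r_0^{-2}-|x|^{-2}\big)$$
is a supersolution for each component of $\pm v$. Testing with the positive part of the difference, which belongs to $H^1(dV)$, shows that it is an upper bound. Thus $\sup|v|\le Ck^D\|f\|_{**}$.

The function $v(x/\sqrt{-t})$ solves the heat equation on $\{|x|>r_0\}\times(-1,0)$ with a source bounded by $\|f\|_{**}|x|^{-2}$. Apply the interior gradient estimate at $|x|=2r_0$, $-\frac12\le t<0$. It gives $|x||\nabla v(x)|\le Ck^D\|f\|_{**}$ for $|x|\ge3r_0$. The remaining region is covered by (4.1). ∎

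***Proof of Theorem 1.3.*** We look for $u=\hat u/|\hat u|$, where $\hat u=\bar u+v$ and $v$ is an equivariant tangent field. Put
$$l=\log(1+|v|^2),\qquad H=\Delta_*\hat u-\nabla l\cdot\nabla\hat u,\qquad\mathcal T(v)=H-(H\cdot\bar u)\hat u.$$
The field $\mathcal T(v)$ is tangent at $\bar u$, because $\hat u\cdot\bar u=1$. Since $|\hat u|\Delta_*u-H$ is parallel to $\hat u$,
$$u\times\Delta_*u=|\hat u|^{-2}\,\hat u\times\mathcal T(v).\tag{4.2}$$
Expanding gives $\mathcal T(v)=\tau(\bar u)-Lv+\mathcal N(v)$, where
$$\mathcal N(v)=-\nabla l\cdot\Pi\nabla\hat u+\big(2\nabla\bar u\cdot\nabla v+v\cdot\tau(\bar u)-\nabla l\cdot(v\cdot\nabla\bar u)\big)v.$$
Every term is at least quadratic in $(v,\nabla v)$. Outside the wall only $-\nabla l\cdot\nabla v$ remains, and it contains two gradients. Hence, for $\|v\|_*,\|\tilde v\|_*\le1$,
$$\|\mathcal N(v)-\mathcal N(\tilde v)\|_{**}\le Ck\,(\|v\|_*+\|\tilde v\|_*)\,\|v-\tilde v\|_*.$$
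By Proposition 3.3 we also have $\|\tau(\bar u)\|_{**}\le Ck^{-2D-3}$.

Send $v$ to the field given by Lemma 4.1 for $f=\tau(\bar u)+\mathcal N(v)$. On the ball $\|v\|_*\le k^{-D-2}$, this map has Lipschitz constant $O(1/k)$, and the image of $0$ has norm $O(k^{-D-3})$. For large $k$ it therefore has a fixed point $v$ in that ball. This field lies in $W^{2,p}_{\rm loc}$ for all finite $p$, and $\mathcal T(v)=-\lambda v_0$.

It remains to show that $\lambda=0$. The function $e_3\cdot(u\times\Delta_*u)$ is the divergence, with respect to $dV$, of the bounded field $e_3\cdot(u\times\nabla u)$. Its integral vanishes, so (4.2) gives
$$0=\lambda\int|\hat u|^{-2}(e_3\times\hat u)\cdot v_0\,dV=\lambda\big(\|v_0\|^2+O(k^{-D-2})\big).$$
By (3.9), $\lambda=0$. Thus $u\times\Delta_*u=0$, which means $\tau(u)=0$. By elliptic regularity, $u_k:=u$ is smooth.

Let $\Sigma$ be the part of $M$ lying over $\gamma$. Property (i) is the equivariance of $u_k$. Properties (ii) and (iv) follow from Proposition 3.3 and $\|v\|_*\le k^{-D-2}$. The same bound gives $\|\nabla(u_k-\bar u)\|_{L^\infty}\to0$. By (3.2) and $\int\rho=2$,
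$$E(u_k)/k\to2c_0\mathcal L(\gamma)>0,$$
which is (iii). ∎

***Proof of Theorems 1.1 and 1.2.*** Theorem 1.2 and Theorem 1.1(i) follow at once from Theorem 1.3.

For Theorem 1.1(ii), the formula for $\|\nabla m_j(\cdot,t)\|_{L^\infty}$ comes from (1.1). By (i),
$$|\nabla m_j(x,t)|\le C_j\big(|x|+\sqrt{-t}\big)^{-1}.$$
Interior parabolic estimates for (HF) then bound all derivatives of $m_j$ on compact subsets of $\mathbb R^d\setminus\{0\}$, uniformly as $t\to0^-$. This gives the smooth extension. ∎

## 5. Appendix

We verify (2.3) and (3.5).

In case (G), up to a constant,
$$\log w=s-\tfrac12e^{2s}+b\log(\sqrt b+\eta)-\tfrac12(\sqrt b+\eta)^2,$$
and (2.3) follows directly. In case (S),
$$\log w=\big((a+b)\log\sinh\varrho-(a+b+1)\log\cosh\varrho\big)+\big(a\log\cos\omega+b\log\sin\omega\big),$$
and $\coth\varrho_0=\sqrt\kappa$. The first four $\varrho$-derivatives of the first bracket at $\varrho_0$ are
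$$0,\qquad-2,\qquad2(\kappa^{1/2}+\kappa^{-1/2}),\qquad4-6\kappa-6\kappa^{-1}.$$
The first four $\eta$-derivatives of the second bracket at $\eta=0$ are
$$0,\qquad-2,\qquad2\nu,\qquad-6\nu^2-16(\kappa-1).$$
Since $s=\varrho_0-\varrho$, this is (2.3).

Now let $\mu^2=2$, and set
$$c_1=-2\sqrt\kappa,\qquad c_2=-\frac{1+\kappa}{\sqrt\kappa},\qquad S_0=s^2+\eta^2,\qquad S_1=s'^2+\eta'^2.$$
By (2.2) and (2.3), $F_0/(2w_0)=1+L_2+L_3+L_4+\cdots$, where
$$L_2=S_1-S_0,\qquad L_3=c_1s\eta'^2+\frac{c_2}3s^3+\frac\nu3\eta^3,$$
$$L_4=(1+\kappa)s^2\eta'^2+\Big(\frac16-\frac{\kappa+\kappa^{-1}}4\Big)s^4-\Big(\frac{\nu^2}4+\frac{2(\kappa-1)}3\Big)\eta^4+\frac{S_0^2-S_1^2}2-S_0S_1.$$
The quartic part $\Lambda$ of $\Phi$ is the sum of two contributions.

*The mean of $L_4$ along $\gamma_{A,B}$.* Along this curve,
$$S_0=2I+2\operatorname{Re}\big((A^2+B^2)e^{2i\theta}\big),\qquad S_1=4I-S_0.$$
We also have $|A^2+B^2|^2=I^2-4h^2$ and $\operatorname{Re}(A^2\bar B^2)=2y^2-z_1z_2$. The means of $S_0^2$ and $S_1^2$ agree, and the mean of $S_0S_1$ is $2I^2+8h^2$. Hence the mean of $L_4$ is
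$$(1+\kappa)(6z_1z_2-4y^2)+\Big(1-\frac32(\kappa+\kappa^{-1})\Big)z_1^2-\Big(\frac32\nu^2+4\kappa-4\Big)z_2^2-2I^2-8(z_1z_2-y^2).\tag{5.1}$$

*The correction due to $\psi$.* The variational derivative of $L_3$ at $\gamma_{A,B}$ is
$$K=\big(c_1\eta'^2+c_2s^2,\ -2c_1(s\eta')'+\nu\eta^2\big)=K_0+K_2e^{2i\theta}+\bar K_2e^{-2i\theta},$$
with
$$K_0=2(c_2z_1+c_1z_2,\ \nu z_2),\qquad K_2=(c_2A^2-c_1B^2,\ 4c_1AB+\nu B^2).$$
The quadratic part of $\psi$ is the critical point of the mean of $L_2(\psi)+K\cdot\psi$. On the Fourier mode $j$, the form $L_2$ is multiplication by $j^2-1$. The critical value is therefore $\frac14|K_0|^2-\frac16|K_2|^2$, that is,
$$(c_2z_1+c_1z_2)^2+\nu^2z_2^2-\frac16\Big(c_2^2z_1^2+(c_1^2+\nu^2)z_2^2-2c_1c_2(2y^2-z_1z_2)+16c_1^2z_1z_2+8c_1\nu z_2y\Big).\tag{5.2}$$

Add (5.1) and (5.2), using $c_1^2=4\kappa$, $c_1c_2=2(1+\kappa)$ and $c_2^2=\kappa+\kappa^{-1}+2$. The result is
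$$\frac32\Lambda=-3I^2+(4-\kappa-\kappa^{-1})z_1^2+(6-\kappa-\nu^2)z_2^2+2(1-\kappa)z_1z_2+4(2-\kappa)y^2+4\nu\sqrt\kappa\,z_2y.$$
Substituting $2z_1z_2=I^2-z_1^2-z_2^2$ gives (3.5).
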